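\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Periodic data without fiber bunching]{Periodic data of H\"older cocycles without fiber bunching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every polynomial relation satisfied by the periodic data of a H\"older matrix cocycle holds on an algebraic group to which the cocycle can be measurably reduced. There is no bunching hypothesis, and the base is any ergodic measure of a hyperbolic homeomorphism or any ergodic hyperbolic measure of a diffeomorphism. In particular, periodic traces determine a cocycle up to measurable cohomology and semisimplification. We also show that continuity cannot be added. For a generic element of an explicit open set of irreducible $SL(2,\R)$ cocycles, the cocycles with conjugate periodic data cannot be classified up to continuous cohomology, even by countable structures.
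\end{abstract}

\maketitle

\section{Introduction}

Let $f:M\to M$ be a map with hyperbolic behavior and let $A,B:M\to GL(d,\R)$ be H\"older cocycles over $f$. They are \emph{cohomologous} if
\begin{equation}\label{eq:coh}
A(x)=P(f(x))B(x)P(x)^{-1}
\end{equation}
for some map $P$. In that case the return maps $A^n(p)$ and $B^n(p)$ are conjugate whenever $f^n(p)=p$. We ask how much of the cohomology class of a cocycle can be recovered from these \emph{periodic data}.

For $B=Id$ the question goes back to Liv\v{s}ic \cite{L} and was settled by Kalinin \cite{K}. Measurable versions for hyperbolic measures are due to Backes and Poletti \cite{BP} and to Zou and Cao \cite{ZC}. For two cocycles, Parry \cite{P} and Schmidt \cite{Sch} treated compact groups and cocycles of bounded distortion. Backes \cite{B} and Sadovskaya \cite{S2} then found a H\"older solution $P$ when the cocycles are fiber bunched and their periodic data are conjugated by a H\"older map. For cocycles with constant or nearly constant periodic data, see \cite{DG,KS}. Ceki\'c and Lefeuvre \cite{CL} showed that traces suffice for unitary cocycles over Anosov flows, and asked about the non-unitary case.

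These results all restrict the distortion or the spectrum of the cocycles. Most of them also require the conjugacy between the periodic data to be regular. In the present paper we remove both kinds of hypotheses, and we obtain one positive and one negative answer.

In the measurable category, periodic data determine a cocycle up to semisimplification. This follows from a general principle (Theorem \ref{thm:main}): periodic data are Zariski dense, in a suitable sense, in Zimmer's algebraic hull. Kalinin \cite{K} proved that periodic orbits see the Lyapunov exponents of every ergodic measure. The principle says that they also see all its polynomial constraints. Their role is that of Frobenius elements in the theorem that traces determine a semisimple Galois representation.

In the continuous category there is no classification, by periodic data or by any other Borel assignment of countable invariants (Theorem \ref{thm:wild}). Special cocycles with conjugate periodic data that are not cohomologous were known \cite{S1}, and so were discontinuous solutions of \eqref{eq:coh} for triangular cocycles \cite{PW}. The failure found here is generic in an open set of irreducible cocycles.

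We borrow several tools. Shadowing in Lyapunov charts comes from Katok \cite{KM} and Kalinin \cite{K}. Holonomies, also along non-uniformly bunched orbits, come from Bonatti, G\'omez-Mont and Viana \cite{BGV,V}. Homoclinic loops were used by Parry \cite{P} and Schmidt \cite{Sch}, and their characters by Ceki\'c and Lefeuvre \cite{CL}. In the unitary case, loops can be multiplied because the powers of a unitary matrix return close to the identity. We replace this recurrence by a decay argument, applied to each Lyapunov weight of a tensor representation. It shows that the loops span an algebra.

\section{Definitions and Statements}

\begin{definition}
A homeomorphism $f$ of a compact metric space $M$ is \emph{hyperbolic} if, for some $C_1,\lambda,\varepsilon_0>0$ and all $n\ge0$, the following holds. The map $f^n$ contracts distances in each local stable set $W^s_{\varepsilon_0}(x)$ by the factor $C_1e^{-\lambda n}$, and $f^{-n}$ does the same in each $W^u_{\varepsilon_0}(x)$. Moreover, for $x,y$ close enough, $W^s_{\varepsilon_0}(x)\cap W^u_{\varepsilon_0}(y)$ is a single point $[x,y]$, which depends continuously on $(x,y)$.
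\end{definition}

\begin{definition}
A \emph{hyperbolic system} is a pair $(f,\mu)$, where $\mu$ is an ergodic $f$-invariant probability and one of the following holds:
\begin{itemize}
\item[(U)] $f$ is a hyperbolic homeomorphism;
\item[(N)] $f$ is a $C^{1+\text{H\"older}}$ diffeomorphism of a closed manifold and $\mu$ has no zero Lyapunov exponent.
\end{itemize}
\end{definition}

We write $A^n(x)=A(f^{n-1}(x))\cdots A(x)$. Two cocycles are \emph{$\mu$-cohomologous} if \eqref{eq:coh} holds $\mu$-almost everywhere with $P$ measurable. To treat several cocycles at once, we let
$$G=GL(d_1,\R)\times\dots\times GL(d_l,\R)\subset GL(d,\R).$$
A \emph{H\"older polynomial} is a vector-valued function $\varphi(x,h)$ that is polynomial in the entries of the matrix $h$, with coefficients that are H\"older functions of $x\in M$.

\begin{theorem}\label{thm:main}
Let $(f,\mu)$ be a hyperbolic system, $A:M\to G$ a H\"older map and $\varphi$ a H\"older polynomial. Suppose that
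\begin{equation}\label{eq:hyp}
\varphi(y,A^n(y))=0\qquad\text{whenever } n\ge1\text{ and }f^n(y)=y.
\end{equation}
Then there are a periodic point $p$, a real algebraic subgroup $\mathcal H\subset G$ and a measurable map $P:M\to G$ such that
$$P(f(x))^{-1}A(x)P(x)\in\mathcal H\ \text{ for $\mu$-a.e.\ }x,\qquad \varphi(p,h)=0\ \text{ for all }h\in\mathcal H.$$
It is enough to assume \eqref{eq:hyp} for the periodic orbits whose invariant probability lies in a given weak$^*$ neighborhood of $\mu$.
\end{theorem}

The \emph{algebraic hull} of $(A,\mu)$ is a minimal algebraic subgroup of $G$ into which $A$ can be measurably reduced. It is conjugate to a subgroup of every other such group \cite[\S9.2]{Z}. In the three corollaries below, $(f,\mu)$ is a hyperbolic system and $A,B$ are arbitrary H\"older cocycles.

\begin{corollary}\label{cor:hull}
A conjugation-invariant polynomial that vanishes on the periodic data of $A$ vanishes on the algebraic hull of $(A,\mu)$. If the periodic data lie in an algebraic subgroup $\mathcal H_0$, then $A$ is $\mu$-cohomologous to a cocycle with values in $\mathcal H_0$.
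\end{corollary}

The next statement has the hypothesis of the theorem of Backes \cite{B}, with fiber bunching removed.

\begin{corollary}\label{cor:Q}
Suppose that $A^n(y)=Q(y)B^n(y)Q(y)^{-1}$ whenever $f^n(y)=y$, where $Q:M\to GL(d,\R)$ is H\"older. Then $A$ and $B$ are $\mu$-cohomologous.
\end{corollary}

We can also remove $Q$.

\begin{corollary}\label{cor:trace}
Suppose that $\tr A^n(y)=\tr B^n(y)$ whenever $f^n(y)=y$. Then $A$ and $B$ are $\mu$-cohomologous to block triangular cocycles with the same diagonal blocks. If both are direct sums of cocycles without proper measurable invariant subbundles, for instance if both have simple Lyapunov spectrum, then $A$ and $B$ are $\mu$-cohomologous.

Conversely, in case {\rm(U)}, if the first conclusion holds for every ergodic $\mu$, then the periodic traces agree.
\end{corollary}

The triangular form is needed, since a unipotent cocycle has the same traces as the identity.

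We turn to the negative result. Let $f$ be a transitive subshift of finite type, with $\dist(x,y)=2^{-\min\{|i|:\,x_i\ne y_i\}}$, and fix $\alpha>0$. Let $\mathcal C$ be the closure of the locally constant maps $M\to SL(2,\R)$ in the $\alpha$-H\"older norm $\|\cdot\|_\alpha$. It is a complete separable metric space, and it contains all $SL(2,\R)$ cocycles with a larger H\"older exponent. Let $\mathcal U\subset\mathcal C$ be the open set of cocycles $A$ that have
\begin{itemize}
\item an \emph{elliptic} periodic point $q=f^n(q)$, that is, $|\tr A^n(q)|<2$; and
\item a periodic point $p=f^k(p)$ such that $A^k(p)$ has spectral radius larger than $2^{\alpha k}$.
\end{itemize}
These cocycles preserve no continuous line field and no continuous conformal structure. By a theorem of Avila (see \cite{ABY}), the first condition holds for a generic cocycle that is not uniformly hyperbolic.

\begin{theorem}\label{thm:wild}
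For every $A$ in a residual subset of $\mathcal U$ there is a continuous map $t\mapsto B_t$ from $[0,1]^{\N}$ to $\mathcal C$, with $B_0=A$, such that:
\begin{enumerate}
\item $B_t(x)=P_t(f(x))A(x)P_t(x)^{-1}$ for every $x\in M$, where $P_t$ is Borel and $\|P_t^{\pm1}\|\le2$;
\item $B_s$ and $B_t$ are continuously cohomologous if and only if $s_k-t_k\to0$.
\end{enumerate}
\end{theorem}

Thus every neighborhood of $A$ meets continuum many cohomology classes whose periodic data are boundedly conjugate to those of $A$. The relation in (2) is not classifiable by countable structures. Indeed, Hjorth \cite{H} proved this for equality modulo $c_0$ on $\R^\N$, which reduces to the relation in (2) by $t\mapsto(\min\{1,\max\{0,t_k-j\}\})_{k\in\N,\,j\in\Z}$. Consequently, there is no Borel way to assign a real number, a sequence of matrices or an isomorphism type of countable structures to each $B_t$ so as to obtain a complete invariant of continuous cohomology.

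Sections \ref{sec:model}--\ref{sec:end} prove Theorem \ref{thm:main} and its corollaries. Section \ref{sec:wild} is independent of them and proves Theorem \ref{thm:wild}.

\section{Building a Symbolic Model}\label{sec:model}

Given a compact set $K\subset M$, a \emph{letter} is a pair $(z,n)$ with $n\ge1$ and $z,f^n(z)\in K$. We call $n$ its \emph{duration}. Let $\Sigma$ be the space of bi-infinite sequences of letters and $\sigma$ its shift.

A sequence $\omega=((z_i,n_i))_{i\in\Z}$ has \emph{junction times} $t_0=0$, $t_{i+1}=t_i+n_i$, and defines the pseudo-orbit
$$x_j(\omega)=f^{j-t_i}(z_i),\qquad t_i\le j<t_{i+1}.$$
Let $r_j$ be the distance from $j$ to the nearest junction time.

For $-\infty\le s\le0\le t\le\infty$, we say that $\omega$ and $\omega'$ \emph{agree on $[s,t]$} if $\omega_i=\omega'_i$ for $-b\le i<b'$, where $0\le b,b'\le\infty$, $t_{-b}\le s$ and $t_{b'}\ge t$. In that case we put
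$$e_j=\max\{0,\min\{j-s,t-j\}\}.$$
When proving an estimate in terms of $e_j$, we may assume that finite endpoints $s,t$ are junction times. The letter $C$ denotes constants independent of sequences and times.

\begin{lemma}\label{lem:shadow}
There are $\lambda>0$ and a compact set $K_0$ with $\mu(K_0)>0$ with the following property. For every $\delta>0$ and every compact $K\subset K_0$ of small enough diameter there is a Borel map $\pi:\Sigma\to M$ such that:
\begin{enumerate}
\item[(a)] $\pi\sigma\omega=f^{n_0}(\pi\omega)$, and $\pi\omega=z_0$ if $(x_j(\omega))$ is a true orbit;
\item[(b)] $\dist(f^j(\pi\omega),x_j(\omega))\le\delta e^{-\lambda r_j}$;
\item[(c)] $\dist(f^j(\pi\omega),f^j(\pi\omega'))\le Ce^{-\lambda e_j}$ if $\omega,\omega'$ agree on $[s,t]$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (U), take $K_0=M$. Let $\pi\omega$ be the unique point that $\delta'$-shadows the pseudo-orbit, with $\delta'$ small \cite[Ch.~7]{R}. Uniqueness gives (a). Two orbits that stay $2\delta'$-close at the times $0,\dots,n$ are $\delta''e^{-\lambda\min\{j,n-j\}}$-close at time $j$, where $\delta''\to0$ as $\delta'\to0$. To see this, compare both with the orbit of the bracket of their initial points. This gives (b) and (c).

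In case (N), we use Pesin charts \cite[\S S.3]{KM}. There is $\chi_0>0$ such that, for every small $\varepsilon_1>0$, almost every $x$ has a chart $\Phi_x=\exp_x\circ\, C_x$ and a radius $\varrho(x)>0$ with these properties:
\begin{itemize}
\item $C_x$ is a linear isomorphism of uniformly bounded norm, $C_x$ and $\varrho(x)$ are measurable in $x$, and $e^{-\varepsilon_1}\le\varrho(f(x))/\varrho(x)\le e^{\varepsilon_1}$;
\item on the ball of radius $\varrho(x)$, the map $\Phi_{f(x)}^{-1}f\Phi_x$ fixes $0$ and differs from a linear map $J_x$ by an $\varepsilon_1$-Lipschitz map;
\item the $J_x$ are uniformly bounded and preserve a fixed splitting, contracting one summand and expanding the other by a factor of at least $e^{\chi_0}$.
\end{itemize}
Put $\lambda=\chi_0/2$. For any sequence $J_j$ of these linear maps, the operator $v\mapsto(v_{j+1}-J_jv_j)_j$ is inverted by geometric series. The inverse is bounded, by a constant depending only on $\chi_0$, in every norm $\sup_jw_j|v_j|$ with $w_j\ge1$ and $e^{-\lambda}\le w_{j+1}/w_j\le e^\lambda$. Fix $\varepsilon_1<\lambda$ small in terms of this constant. Let $K_0$ be a compact set of positive measure on which $C_x$ and $\varrho$ are continuous.

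Write $x_j=x_j(\omega)$ and $F_j=\Phi_{x_{j+1}}^{-1}f\Phi_{x_j}$. If $K$ has small diameter, the changes of chart at the junctions are $C^1$-close to the identity. So $F_j-J_{x_j}$ is $2\varepsilon_1$-Lipschitz, and $F_j(0)$ vanishes except at the junctions, where it is as small as we wish. Moreover $\varrho(x_j)\ge e^{-\varepsilon_1r_j}\min_{K_0}\varrho$. For small $\delta'$, and then small enough $K$, the contraction principle gives a unique solution of $v_{j+1}=F_j(v_j)$ with $|v_j|\le\delta'e^{-\lambda r_j}$. Set $\pi\omega=\Phi_{x_0}(v_0)$. Then (a) and (b) hold.

For (c), let $u_j=v_j-v'_j$ for $s\le j<t$ and $u_j=0$ otherwise. Then $|u_{j+1}-J_{x_j}u_j|\le2\varepsilon_1|u_j|$, except at the two ends, where it is bounded. Apply the bound on the inverse with $w_j=e^{\lambda\min\{e_j,k\}}$, and let $k\to\infty$.
\end{proof}

We now fix the constants. Let $\alpha$ be a H\"older exponent for both $A$ and $\varphi$, and let $m\ge1$ bound the degree of $\varphi$. Let $\Xi$ be the finite set of all sums of at most $m$ Lyapunov exponents of $(A,\mu)$, allowing repetitions and the empty sum. Choose $\gamma>0$ smaller than the distance between any two elements of $\Xi$, and put
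$$\kappa=\tfrac14\min\{\alpha\lambda,\gamma\},\qquad \varepsilon=\frac{\kappa}{40m}.$$

Apply the Oseledets--Pesin reduction theorem \cite[\S S.2]{KM} in each factor of $G$. It splits each $\R^{d_i}$ into coordinate subspaces, called \emph{blocks}, one for each exponent $\chi$ of that factor. It also gives a measurable $L:M\to G$ such that $D(x)=L(f(x))A(x)L(x)^{-1}$ is block diagonal, and
$$\|D(x)^{\pm1}\|\le e^{\pm\chi+\varepsilon}\ \text{ on a block of exponent }\chi,\qquad
\|L(f^j(x))^{\pm1}\|\le\ell(x)e^{\varepsilon|j|},$$
with $\ell$ finite almost everywhere. Choose a compact $K_1\subset K_0$ of positive measure on which $\ell$ is bounded and $L$ is continuous. Our set $K$ will be a compact subset of $K_1$ of positive measure and small diameter.

Suppose that \eqref{eq:hyp} is assumed only near $\mu$. We then also require the Birkhoff averages of the finitely many functions defining the neighborhood to converge uniformly on $K_1$. If $\mu$ is non-atomic, we take $K$ near a non-periodic point, so that all letters have long duration. If $\mu$ is atomic, we take $K$ to be a point. For small $\delta$, Lemma \ref{lem:shadow} then shows that \eqref{eq:hyp} applies to $\pi\omega$ for every periodic $\omega$.

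For $\omega\in\Sigma$ define
$$L_j=L(x_j(\omega)),\qquad D_j=D(x_j(\omega)),\qquad \hat A_j=L_{j+1}A(f^j(\pi\omega))L_j^{-1}.$$
We have $\|L_j^{\pm1}\|\le e^{\varepsilon r_j}\sup_{K_1}\ell$ and $2\varepsilon<\alpha\lambda$. By Lemma \ref{lem:shadow}(b) and the continuity of $L$ on $K_1$, the number
$$\eta=\sup_{\omega,j}\|\hat A_j-D_j\|$$
is as small as we wish when $\delta$ and the diameter of $K$ are small.

Suppose that $\omega,\omega'$ agree on $[s,t]$, and use primes for the objects attached to $\omega'$. Then
\begin{equation}\label{eq:Adiff}
\|\hat A_j-\hat A'_j\|+\|D_j-D'_j\|\le Ce^{-\kappa e_j}.
\end{equation}
Indeed, if $e_j\ge2$, the two sequences use the same $L_j,L_{j+1},D_j$ and $r_j\le e_j$, so Lemma \ref{lem:shadow}(c) applies. Otherwise we use that all these matrices are bounded.

\begin{lemma}\label{lem:diag}
If $\eta$ is small enough, there are $S_j(\omega)\in G$ with $\|S_j-Id\|\le\frac12$ and $S_j(\sigma\omega)=S_{j+n_0}(\omega)$ such that $\Delta_j=S_{j+1}^{-1}\hat A_jS_j$ is block diagonal and
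\begin{equation}\label{eq:conf}
\|\Delta_j^{\pm1}\|\le e^{\pm\chi+2\varepsilon}\quad\text{on a block of exponent }\chi.
\end{equation}
If $\omega,\omega'$ agree on $[s,t]$, then
\begin{equation}\label{eq:Ddiff}
\|S_j-S'_j\|+\|\Delta_j-\Delta'_j\|\le Ce^{-\kappa e_j}.
\end{equation}
\end{lemma}

\begin{proof}
We work in one factor of $G$, so that different blocks have different exponents. Let $[\cdot]_{\rm d}$ and $[\cdot]_{\rm o}$ denote the block diagonal and off-diagonal parts of a matrix. Put $E_j=\hat A_j-D_j$ and look for $S_j=Id+Y_j$ with $Y_j$ off-diagonal. The equation $\hat A_jS_j=S_{j+1}\Delta_j$ is equivalent to $\Delta_j=D_j+[E_jS_j]_{\rm d}$ together with
\begin{equation}\label{eq:Y}
Y_{j+1}D_j-D_jY_j=[E_jS_j]_{\rm o}-Y_{j+1}[E_jS_j]_{\rm d}.
\end{equation}

On each off-diagonal block, either $Y\mapsto D_jYD_j^{-1}$ or its inverse contracts by $e^{-\gamma+2\varepsilon}$, and the alternative does not depend on $j$. So the operator on the left of \eqref{eq:Y} is inverted by geometric series. Since $\kappa+2\varepsilon<\gamma$, the inverse is uniformly bounded in the supremum norm and in the norms with weights $e^{\kappa\min\{e_j,k\}}$. On the unit ball, the right side has size and Lipschitz constant $O(\eta)$. Hence there is a unique solution in that ball, and it is $O(\eta)$. This gives \eqref{eq:conf} and the equivariance.

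Now subtract the equations for $\omega$ and $\omega'$, and put $W=Y-Y'$. By \eqref{eq:Adiff},
$$\|W_{j+1}D_j-D_jW_j\|\le O(\eta)(\|W_j\|+\|W_{j+1}\|)+Ce^{-\kappa e_j}.$$
The weighted bound, with $k\to\infty$, gives \eqref{eq:Ddiff}.
\end{proof}

From now on $K$ is fixed.

\section{Building Holonomies}

Put $\Delta(\omega)=\Delta_{n_0-1}(\omega)\cdots\Delta_0(\omega)$. This is a cocycle over $\sigma$. Although $A$ need not have holonomies, $\Delta$ does, because it is almost conformal on each block. We use them to remove the dependence on the past.

Fix a letter $a$, of duration $n$. Let $o\in\Sigma$ be the constant sequence with value $a$, and put $p=\pi o$ and $g=\Delta(o)$.

\begin{proposition}\label{prop:red}
There are Borel maps $R,\Gamma:\Sigma\to G$, with $R^{\pm1}$ bounded and $\Gamma$ block diagonal, such that:
\begin{enumerate}
\item[(i)] $A^{n_0}(\pi\omega)=R(\sigma\omega)\Gamma(\omega)R(\omega)^{-1}$;
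\item[(ii)] $\Gamma(\omega)$ depends only on $\omega_0,\omega_1,\dots$, and equals $g$ if $\omega_0=a$;
\item[(iii)] if $\omega_i=\omega_i'$ for $0\le i<k+N$, and the letters $\omega_k,\dots,\omega_{k+N-1}$ have total duration $T$, then $\Gamma^k(\omega')=U\Gamma^k(\omega)$ with $\|U-Id\|\le Ce^{-\kappa T/4}$;
\item[(iv)] if $\omega$ and $o$ agree on $[-T,T]$, with $T>0$, then $\|R(\omega)-R(o)\|\le Ce^{-\kappa T/4}$;
\item[(v)] if $\sigma^k\omega=\omega$, then $\Gamma^k(\omega)$ is conjugate to $\Delta^k(\omega)$ by a block diagonal matrix.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\omega,\omega'$ agree on $[-T,\infty]$, where $T\ge0$, and put
$$H_j=(\Delta'_{j-1}\cdots\Delta'_0)^{-1}\Delta_{j-1}\cdots\Delta_0.$$
Using \eqref{eq:conf} and \eqref{eq:Ddiff} on each block, we get $\|H_{j+1}-H_j\|\le Ce^{4\varepsilon j}e^{-\kappa(T+j)}$. So $H^s_{\omega\omega'}=\lim H_j$ exists, and
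\begin{equation}\label{eq:hol}
\|H^s_{\omega\omega'}-H_j\|\le Ce^{-\kappa T-\kappa j/2},\qquad j\ge0,
\end{equation}
where $H_0=Id$. Reversing time, we get $H^u_{\omega\omega'}$ for sequences that agree on $[-\infty,T]$, with the same bound. Both families are uniformly bounded and satisfy
$$H_{\omega'\omega''}H_{\omega\omega'}=H_{\omega\omega''},\qquad
\Delta^k(\omega')H_{\omega\omega'}=H_{\sigma^k\omega,\sigma^k\omega'}\Delta^k(\omega)$$
whenever the terms are defined.

Let $\omega^\flat$ be obtained from $\omega$ by replacing all letters of negative index by $a$. Define
$$\tau(\omega)=H^s_{\omega^\flat\omega}H^u_{o\omega^\flat},\qquad
\Gamma(\omega)=\tau(\sigma\omega)^{-1}\Delta(\omega)\tau(\omega),\qquad
R(\omega)=L_0^{-1}S_0\tau(\omega).$$
Properties (i) and (v) are immediate.

If $\omega$ and $\omega'$ have the same future, then $\tau(\omega')=H^s_{\omega\omega'}\tau(\omega)$, and likewise for their shifts. Hence $\Gamma(\omega)=\Gamma(\omega')$. If $\omega=\omega^\flat$ and $\omega_0=a$, then
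$$\Gamma(\omega)=(H^u_{o,\sigma\omega})^{-1}\Delta(\omega)H^u_{o\omega}=g.$$
This proves (ii).

Next we claim that
\begin{equation}\label{eq:tau}
\|\tau(\omega)-\tau(\omega')\|\le Ce^{-\kappa T/4}\quad\text{if $\omega,\omega'$ agree on }[-T,T].
\end{equation}
The unstable factors differ by $O(e^{-\kappa T})$, because $\omega^\flat$ and $(\omega')^\flat$ agree on $[-\infty,T]$. By \eqref{eq:hol}, each stable factor is within $O(e^{-\kappa T/4})$ of its approximation at time $\lfloor T/2\rfloor$. By \eqref{eq:Ddiff}, corresponding matrices in these two finite products differ by $O(e^{-\kappa T/2})$. Telescoping on each block, the products differ by $O(Te^{2\varepsilon T}e^{-\kappa T/2})$. This proves \eqref{eq:tau}. Together with \eqref{eq:Ddiff} it gives (iv).

For (iii) we may assume, by (ii), that both sequences have all their letters of negative index equal to $a$. Then $\tau(\omega')=H^u_{\omega\omega'}\tau(\omega)$, and therefore $\Gamma^k(\omega')=U\Gamma^k(\omega)$ with
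$$U=\tau(\sigma^k\omega')^{-1}H^u_{\sigma^k\omega,\sigma^k\omega'}\tau(\sigma^k\omega).$$
The sequences $\sigma^k\omega$ and $\sigma^k\omega'$ agree on $[-\infty,T]$, so \eqref{eq:hol} and \eqref{eq:tau} give the required bound.
\end{proof}

\section{Constructing the group}

Consider the representation
$$\rho(h)=\bigoplus_{k=0}^mh^{\otimes k}\qquad\text{on}\qquad V=\bigoplus_{k=0}^m(\R^d)^{\otimes k}.$$
We have $V=\bigoplus_{\xi\in\Xi}V_\xi$, where $V_\xi$ is spanned by the tensor products of blocks whose exponents add up to $\xi$. For block diagonal $h$, let $\rho_\xi(h)\in\operatorname{End}(V_\xi)$ be the restriction of $\rho(h)$. We embed $\operatorname{End}(V_\xi)$ in $\operatorname{End}(V)$ by extending by zero.

By \eqref{eq:conf}, $\|\rho_\xi(g)\|\le e^{(\xi+2m\varepsilon)n}$. If $\sigma^k\omega=\omega$ and the first $k$ letters have total duration $t$, then by Proposition \ref{prop:red}(v) every eigenvalue $\zeta$ of $\rho_\xi(\Gamma^k(\omega))$ on $V_\xi$ satisfies
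\begin{equation}\label{eq:eig}
e^{(\xi-2m\varepsilon)t}\le|\zeta|\le e^{(\xi+2m\varepsilon)t}.
\end{equation}

For a finite word $w$ with $|w|$ letters, define
$$\Psi(w)=\Gamma^{|w|}(waaa\cdots),\qquad \mathcal R_\xi=\operatorname{span}\{\rho_\xi(\Psi(w)):w\text{ a word}\}.$$
The empty word shows that $\mathcal R_\xi$ contains the identity of $V_\xi$. The following fact will turn approximate identities into exact ones.

\begin{lemma}\label{lem:decay}
Let $F$ be a linear map of a finite-dimensional space whose eigenvalues all have modulus at least $r>0$. Let $\theta$ be a linear functional and $v$ a vector. If $\theta(F^Nv)=O(r_1^N)$ for some $0<r_1<r$, then $\theta(v)=0$.
\end{lemma}

\begin{proof}
The rational function $\theta((Id-zF)^{-1}v)=\sum_{N\ge0}\theta(F^Nv)z^N$ has no pole in $|z|>1/r$ and none in $|z|<1/r_1$. It vanishes at infinity, so it is zero.
\end{proof}

\begin{lemma}\label{lem:alg}
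Each $\mathcal R_\xi$ is an algebra.
\end{lemma}

\begin{proof}
Fix words $u$ and $w$. By Proposition \ref{prop:red}(ii) and (iii),
$$\Psi(wa^Nu)=\Psi(u)\,g^NU_N\Psi(w),\qquad\|U_N-Id\|\le Ce^{-\kappa nN/4}.$$
Let $\theta$ be a linear functional that vanishes on $\mathcal R_\xi$. It vanishes on $\rho_\xi(\Psi(wa^Nu))$, so
$$\theta\big(\rho_\xi(\Psi(u))\rho_\xi(g)^N\rho_\xi(\Psi(w))\big)=O\big(e^{(\xi+2m\varepsilon-\kappa/4)nN}\big).$$
The eigenvalues of $\rho_\xi(g)$ have modulus at least $e^{(\xi-2m\varepsilon)n}$, and $4m\varepsilon<\kappa/4$. By Lemma \ref{lem:decay}, $\theta$ vanishes on $\rho_\xi(\Psi(u))\rho_\xi(\Psi(w))$. As $\theta$ was arbitrary, this product lies in $\mathcal R_\xi$.
\end{proof}

Write $\varphi(x,h)=\Lambda^x(\rho(h))$, where $\Lambda^x$ is a linear map on $\operatorname{End}(V)$ that is $\alpha$-H\"older in $x$. Define
$$\Lambda_\omega(Z)=\Lambda^{\pi\omega}\big(\rho(R(\omega))\,Z\,\rho(R(\omega))^{-1}\big).$$

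\begin{lemma}\label{lem:vanish}
$\Lambda_o$ vanishes on each $\mathcal R_\xi$.
\end{lemma}

\begin{proof}
We first separate the weights. Let $\sigma^k\omega=\omega$ and $h=\Gamma^k(\omega)$. Apply \eqref{eq:hyp} at $\pi\omega$ to all multiples of the period. By Proposition \ref{prop:red}(i), this gives $\Lambda_\omega(\rho(h)^j)=0$ for all $j\ge1$. The annuli in \eqref{eq:eig} are disjoint, since $4m\varepsilon<\gamma$. So the projection onto $V_\xi$ is a polynomial in $\rho(h)$, and $\rho_\xi(h)$ is a polynomial in $\rho(h)$ without constant term. Therefore
\begin{equation}\label{eq:sep}
\Lambda_\omega\big(\rho_\xi(\Gamma^k(\omega))\big)=0\qquad\text{for every }\xi\in\Xi.
\end{equation}

Now fix a word $w$, and let $\omega^N$ be the periodic sequence that repeats $a^Nwa^N$ starting at index $0$. By Proposition \ref{prop:red}(ii) and (iii),
$$\Gamma^{2N+|w|}(\omega^N)=g^NU_N\Psi(w)g^N,\qquad\|U_N-Id\|\le Ce^{-\kappa nN/4}.$$
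The sequences $\omega^N$ and $o$ agree on $[-nN,nN]$. By Proposition \ref{prop:red}(iv) and Lemma \ref{lem:shadow}(c), we have $\|\Lambda_{\omega^N}-\Lambda_o\|\le Ce^{-\kappa nN/4}$. Hence \eqref{eq:sep} gives
$$\Lambda_o\big(\rho_\xi(g)^N\rho_\xi(\Psi(w))\rho_\xi(g)^N\big)=O\big(e^{(2\xi+4m\varepsilon-\kappa/4)nN}\big).$$
The map $Z\mapsto\rho_\xi(g)Z\rho_\xi(g)$ on $\operatorname{End}(V_\xi)$ has eigenvalues of modulus at least $e^{(2\xi-4m\varepsilon)n}$, and $8m\varepsilon<\kappa/4$. Lemma \ref{lem:decay}, applied to each component of $\Lambda_o$, gives $\Lambda_o(\rho_\xi(\Psi(w)))=0$.
\end{proof}

\section{Concluding the proof of the main result}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal H_1$ be the set of block diagonal $h\in G$ such that $\rho_\xi(h)\in\mathcal R_\xi$ for every $\xi$. It is defined by polynomial equations. It is a group by Lemma \ref{lem:alg}, because a unital matrix algebra contains the inverses of its invertible elements. For $h\in\mathcal H_1$, Lemma \ref{lem:vanish} gives
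$$\varphi\big(p,R(o)hR(o)^{-1}\big)=\sum_{\xi\in\Xi}\Lambda_o(\rho_\xi(h))=0.$$
We take $\mathcal H=R(o)\mathcal H_1R(o)^{-1}$.

Every $\Psi(w)$ belongs to $\mathcal H_1$. For a letter $b$ and a word $w$ we have
$$\Gamma(bwaaa\cdots)=\Psi(w)^{-1}\Psi(bw)\in\mathcal H_1.$$
By Proposition \ref{prop:red}(iii) with $k=1$, every $\Gamma(\omega)$ is a limit of such matrices. So $\Gamma$ takes values in $\mathcal H_1$.

For almost every $x\in K$, the successive returns to $K$ cut the orbit of $x$ into letters. They form a sequence $\omega(x)$ with $\pi\omega(x)=x$. If $n_0$ is the first return time of $x$, then $\omega(f^{n_0}(x))=\sigma\omega(x)$. Define
$$P(f^j(x))=A^j(x)R(\omega(x))R(o)^{-1},\qquad 0\le j<n_0.$$
By ergodicity, this defines a measurable map almost everywhere on $M$. At $y=f^j(x)$, the matrix $P(f(y))^{-1}A(y)P(y)$ is the identity if $j<n_0-1$. If $j=n_0-1$, it equals $R(o)\Gamma(\omega(x))R(o)^{-1}$, by Proposition \ref{prop:red}(i). In both cases it belongs to $\mathcal H$.
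\end{proof}

\begin{proof}[Proof of the corollaries]
For Corollary \ref{cor:hull}, let $\varphi$ be the given invariant polynomial, or a finite system of equations for $\mathcal H_0$. In the first case, use that the hull is conjugate to a subgroup of $\mathcal H$.

For the other two, apply Theorem \ref{thm:main} to the cocycle $(A,B)$ with values in $GL(d,\R)\times GL(d,\R)$, and write $P=(P_1,P_2)$. For Corollary \ref{cor:Q}, take
$$\varphi(x,h_1,h_2)=h_1Q(x)-Q(x)h_2.$$
The two reduced cocycles are then conjugated by the constant matrix $Q(p)$, so $P_1Q(p)P_2^{-1}$ solves \eqref{eq:coh}.

For Corollary \ref{cor:trace}, take $\varphi=\tr h_1-\tr h_2$. The two projections are then representations of $\mathcal H$ with the same character. By the Brauer--Nesbitt theorem in characteristic zero, they have the same composition factors. Bases adapted to composition series give the block triangular forms, with the same diagonal blocks up to their order. By ergodicity, measurable invariant subbundles have constant rank, so the Jordan--H\"older theorem holds for measurable cocycles. This gives the statement on direct sums. For the converse, take $\mu$ supported on a periodic orbit.
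\end{proof}

\section{Constructing non-cohomologous families}\label{sec:wild}

We now prove Theorem \ref{thm:wild}. We look for vectors that are strongly contracted both in the future and in the past. Such a vector allows a change of coordinates of size one that barely changes the cocycle.

Let $A\in\mathcal U$ be locally constant, with $p$ and $q$ as in the definition of $\mathcal U$. Suppose that $A$ depends only on the coordinates $|i|\le L$. Take $L\ge1$ so large that the corresponding cylinder around $q$ contains no other point of the orbits of $p$ and $q$. The return map at $q$ is a rotation $O_\vartheta$ for some inner product. Let $A_\delta$ be $AO_\delta$ on that cylinder and $A$ elsewhere. Then $A_\delta\to A$ in $\mathcal C$ as $\delta\to0$.

Consider an orbit segment that follows $q$ for $m$ periods, with fixed symbols before and after. For large $m$, the product of $A_\delta$ along it has the form
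\begin{equation}\label{eq:rot}
T_2(\delta)\,O_{(m-m_0)(\vartheta+\delta)}\,T_1(\delta),
\end{equation}
where $m_0$ and the continuous functions $T_1,T_2$ do not depend on $m$.

Choose $\delta$ with $(\vartheta+\delta)/\pi$ irrational, and close such segments up through a fixed excursion away from the orbit of $q$. The traces of the resulting periodic orbits have the form $c\cos(m(\vartheta+\delta)+c')$, so infinitely many of them lie in $(-2,2)$. Hence cocycles with two distinct elliptic orbits are dense in $\mathcal U$. It is therefore enough to find a residual subset of an open set $\mathcal V\subset\mathcal U$ on which $p$, $q$ and a second elliptic point $q'$, outside the orbit of $q$, are fixed.

Fix connecting words from $p$ to $q$ and from $q$ to $p$. Let $z^m$ be the point that follows $p$ in the past, then $q$ for $m$ periods, and then $p$ in the future, using these words. The closure $Y$ of the union of the orbits of the $z^m$ contains no periodic orbits other than those of $p$ and $q$. Choose a cylinder $\Omega_0$ containing $q'$ and disjoint from $Y$. For $h\ge2$, let
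$$\Omega_h=\{f^j(x):x\in\Omega_0\text{ has first return time $h$ to }\Omega_0,\ 0<j<h\}.$$
The sets $\Omega_0,\Omega_2,\Omega_3,\dots$ are open, closed and pairwise disjoint. Let $\Omega$ be their union.

Let $\mathcal O_k$ be the set of $A\in\mathcal V$ for which there are $h>k$ and a locally constant matrix function $X$, supported in $\Omega_h$, such that:
\begin{enumerate}
\item[(a)] $X^2=0$ and $\|X\|\le1$ everywhere;
\item[(b)] there are $y,y'\in\Omega_h$ with $\dist(y,y')<1/k$, $\|X(y)\|=1$ and $X(y')=0$;
\item[(c)] the function $E=(X\circ f)A-AX$ satisfies $\|E\|_\alpha+\|EX\|_\alpha<2^{-k}$.
\end{enumerate}

\begin{lemma}\label{lem:bump}
Each $\mathcal O_k$ is open and dense in $\mathcal V$.
\end{lemma}

\begin{proof}
For fixed $X$, condition (c) is open in $A$. To prove density, start from a locally constant cocycle and apply \eqref{eq:rot} along $z^m$. Let $\delta$ range over a given small interval. For large $m$, the intermediate value theorem gives a $\delta$ for which the product maps the expanding eigenline at $p$ to the contracting one.

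Rename this cocycle $A$, and put $z=z^m$. There are then a vector $v$ and a number $\nu>2^\alpha$ such that the vectors $v_j=A^j(z)v$ satisfy
$$|v_j|\le C\nu^{-|j|}\quad(j\in\Z),\qquad \max_j|v_j|=|v_{j_0}|=1.$$
Here $A^j(z)=A^{-j}(f^j(z))^{-1}$ for $j<0$. Let $X_j$ be the matrix $u\mapsto\det(v_j,u)v_j$. Then $X_j^2=0$ and $\|X_j\|=|v_j|^2$. Since $\det A=1$,
\begin{equation}\label{eq:inv}
X_{j+1}A(f^j(z))=A(f^j(z))X_j.
\end{equation}

Enlarge $L$ so that $\Omega_0$ also depends only on the coordinates $|i|\le L$. By transitivity there is a constant $b$ with the following property. For all large $n$, some point $x$ has the same coordinates as $z$ on $[-n,n]$ and visits $\Omega_0$ at a time in $[-n-b,-n]$ and at a time in $[n,n+b]$. It does not visit $\Omega_0$ at the times $|j|\le n-L$, because $z\in Y$. So $x\in\Omega_h$ for some $h\ge2(n-L)$.

Since $M$ is transitive and infinite, there is also a constant $b'>b+L$ such that some $x'$ has the same coordinates as $x$ for $|i|\le n+b+L$, but not for all $|i|\le n+b'$. Let $W$ be the cylinder of $x$ given by the coordinates $|i|\le n+b'$, and put $n'=n-2L$. The sets $f^j(W)$ with $|j|\le n'$ lie in different levels of $\Omega_h$, so they are disjoint. Define $X=X_j$ on $f^j(W)$ for $|j|\le n'$, and $X=0$ elsewhere.

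Condition (a) is clear. For large $n$, condition (b) holds with $y=f^{j_0}(x)$ and $y'=f^{j_0}(x')$. By \eqref{eq:inv}, $E$ vanishes outside $f^{n'}(W)\cup f^{-n'-1}(W)$, and there it is $O(\nu^{-2n})$. Both $E$ and $EX$ depend only on the coordinates $|i|\le2n+C$. Hence
$$\|E\|_\alpha+\|EX\|_\alpha=O\big((2^\alpha/\nu)^{2n}\big),$$
which gives (c) for large $n$.
\end{proof}

\begin{lemma}\label{lem:cent}
Let $A\in\mathcal V$. Let $Z$ be a bounded matrix function on $M$, continuous on $\Omega$, with $Z(f(x))=A(x)Z(x)A(x)^{-1}$ for all $x$. Then $Z$ is a constant scalar matrix on $\Omega$.
\end{lemma}

\begin{proof}
The points homoclinic to the orbit of $q'$ form a dense invariant subset of $\Omega$. Let $x$ be one of them. Since $q'$ is elliptic and $A$ is H\"older, the matrices along the forward orbit of $x$ are summably small perturbations of isometries, for suitable inner products along the orbit of $q'$. So $A^n(x)$ is bounded for $n\ge0$. Take a sequence of times along which $f^n(x)\to q'$ and $A^n(x)$ converges. It shows that $Z(x)$ is conjugate to $Z(q')$. If $Z(q')$ is scalar, the lemma follows by continuity.

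Otherwise, as $Z(q')$ commutes with an elliptic matrix, it equals $c\,Id+c'J$ with $c'\ne0$ and $J^2=-Id$. Then $J(x)=(Z(x)-c\,Id)/c'$ is a bounded invariant complex structure on the homoclinic set. The quadratic forms $u\mapsto\det(u,J(x)u)$ are invariant, definite, bounded and of determinant one. So $A^n$ is uniformly bounded on a dense set, and hence on $M$. This contradicts the choice of $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wild}]
Let $A\in\bigcap_k\mathcal O_k$. Choose functions $X^{(k)}$ satisfying (a)--(c), with increasing heights $h_k$. Let $E^{(k)},y_k,y_k'$ be the associated objects. For $t\in[0,1]^{\N}$, put
$$P_t=Id+\sum_kt_kX^{(k)},\qquad B_t=(P_t\circ f)AP_t^{-1}.$$
The supports are disjoint, so $P_t^{-1}=Id-\sum_kt_kX^{(k)}$ and $\det P_t=1$. This gives (1).

The function $E^{(k)}$ is supported in $\Omega_0\cup\Omega_{h_k}$, where $P_t^{-1}=Id-t_kX^{(k)}$. Therefore
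$$B_t=A+\sum_k\big(t_kE^{(k)}-t_k^2E^{(k)}X^{(k)}\big).$$
By (c), the series converges in the H\"older norm, uniformly in $t$. Its partial sums are conjugates of $A$ by locally constant maps. So $B_t$ belongs to $\mathcal C$ and depends continuously on $t$.

The map
$$P_tP_s^{-1}=Id+\sum_k(t_k-s_k)X^{(k)}$$
conjugates $B_s$ to $B_t$. If $t_k-s_k\to0$, the series converges uniformly, so this map is continuous.

Conversely, let $Q$ be a continuous conjugacy from $B_s$ to $B_t$. The maps $P_s$ and $P_t$ are locally constant on $\Omega$, so $Z=P_t^{-1}QP_s$ satisfies the hypotheses of Lemma \ref{lem:cent}. Thus $Q=cP_tP_s^{-1}$ on $\Omega$ for some $c\ne0$. By (b) and the uniform continuity of $Q$,
$$|c|\,|t_k-s_k|=\|Q(y_k)-Q(y'_k)\|\longrightarrow0.$$
This proves (2).
\end{proof}

\begin{remark}
For $s,t\in\{0,1\}^{\N}$, the cocycles $B_s$ and $B_t$ are H\"older cohomologous exactly when $s_k=t_k$ for all large $k$, and the conjugacy can then be taken locally constant. Eventual equality has no complete Borel invariant with values in a Polish space. The same is therefore true of H\"older cohomology on every neighborhood of a generic $A\in\mathcal U$.
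\end{remark}

\end{document}
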